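\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\fp}{FPdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\vect}{\mathrm{Vec}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ot}{\otimes}
\newcommand{\bx}{\boxtimes}
\newcommand{\un}{\mathbf{1}}
\newcommand{\kk}{\Bbbk}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
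\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\Rg}{\mathrm{R}}
\newcommand{\bra}[1]{\langle #1\rangle}

\title[Galois closures and bounded index]{On Galois closures and bounded index for tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an \'etale algebra $A$ of moderate growth in a braided tensor category generates a finite tensor subcategory. If $\fp(A)\le N$ with $N$ an integer, this subcategory has Frobenius-Perron dimension at most $N!\,e^{2\sqrt N}$, and all its simple objects occur in $A^{\ot(N-1)}$. We deduce that, in characteristic zero, the dominant tensor functors of bounded index between fusion categories all arise from a finite list of algebras, and that a fusion subcategory of bounded index contains one of bounded index whose left and right cosets agree. The possible indices form a discrete set. Lastly, we show that every finite index inclusion of conformal nets has finite depth, and that a connected compact quantum group has no proper quantum subgroup of finite index.
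\end{abstract}

\maketitle

\section*{Introduction}

In this paper we extend to tensor categories a basic fact of group theory: a subgroup of index $n$ contains a normal subgroup of index at most $n!$. Its counterpart for fields is that a separable extension of degree $n$ has a Galois closure of degree at most $n!$.

\medbreak
Let $F:\C\to\D$ be a dominant tensor functor between fusion categories, with right adjoint $R$, and put $A=R(\un)$. The number $\fp(A)=\fp(\C)/\fp(\D)$ is the index of $F$. Following Rieffel \cite{Ri}, Brugui\`eres and Burciu \cite{BB} attached to $F$ an equivalence relation $\approx^F$ on the simple objects of $\C$, and identified its classes with the cosets of the fusion subcategory $\bra A$ generated by $A$. If $F$ is restriction from a finite group $G$ to a subgroup, then $\bra A$ is the representation category of the quotient of $G$ by the normal core of that subgroup. So $\bra A$ plays the part of a Galois closure, and one asks whether its size is controlled by the index alone.

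This is so when $F$ is normal, for $\bra A$ is then the kernel of $F$. Normality is automatic in index $2$, and also when $\C$ is weakly integral and the index is the least prime dividing $\fp(\C)$ \cite{BN1,BN2}. For Hopf subalgebras, the number of tensor powers of $A$ needed to exhaust $\bra A$ is bounded in \cite{BKK} by the number of eigenvalues of multiplication by $A$. For groups these eigenvalues are integers between $0$ and the index, but in general they need not be integers. In symmetric categories one can split a commutative separable algebra by base change, one point at a time \cite{Ba,Pa}. This breaks down for a braiding, since $A\ot A$ need not be commutative. We know of no earlier general bound, even for semisimple Hopf algebras.

\medbreak
Our main result (Theorems \ref{thm-finite} and \ref{thm-bound}) concerns an \'etale, that is, commutative separable, algebra $A$ in an arbitrary braided tensor category. We do not assume that the category is finite or semisimple, and the characteristic is arbitrary. We show that $\bra A$ is a finite tensor category as soon as the length of $A^{\ot k}$ grows at most exponentially. Moreover, if $\fp(A)\le N$ with $N$ an integer, then every simple object of $\bra A$ occurs in $A^{\ot(N-1)}$, and
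$$\fp\bra A\le N!\,e^{2\sqrt N}.$$
The permutation representation of $S_N$ shows that the exponent $N-1$ is optimal, and that the second bound is optimal up to the factor $e^{2\sqrt N}$. We do not know whether this factor can be removed. The growth hypothesis, commutativity and separability are all necessary.

\medbreak
It follows that the dimensions of \'etale algebras form a discrete set, in contrast with the indices of finite depth subfactors, which accumulate at $4$. In characteristic zero, all dominant tensor functors of index at most $N$ between fusion categories are obtained from finitely many algebras, and the size of the classes of $\approx^F$ is bounded in terms of $N$ (Theorem \ref{thm-functor}). A fusion subcategory of index at most $N$ contains a fusion subcategory of index at most $N!\,e^{2\sqrt N}$ whose left and right cosets coincide (Theorem \ref{thm-core}).

\medbreak
There are also consequences for categories with infinitely many simple objects. Carpi, Kawahigashi and Longo \cite{CKL} determined the values below $3+\sqrt3$ of the index of a conformal subnet. We prove that the whole set of finite index values is discrete, and that every finite index inclusion of conformal nets has finite depth. For completely rational nets the latter follows from \cite{Lo}; we need no rationality. We also prove that a compact quantum group acts on the quotient by a finite index quantum subgroup through a finite quantum group.

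\medbreak
The proof rests on a pigeonhole principle. We define a subobject $M_k\subset A^{\ot k}$ of ``$k$-tuples of distinct points'', and show that such a tuple leaves room for at most $\fp(A)-k$ further points. A pigeonhole principle also underlies the theorem of Bergman and Isaacs on fixed rings \cite{BI}. We obtain ours by maximizing a ratio of dimensions, a device familiar from semistability arguments and from Skryabin's freeness theorems \cite{Sk}.

\medbreak
Section \ref{prelim} collects what we need about \'etale algebras and cosets. The pigeonhole principle is proved in Section \ref{config}. We deduce the finiteness of $\bra A$ in Section \ref{finite}, and the bound on its dimension in Section \ref{bound}. Sections \ref{functors} and \ref{core} deal with tensor functors and fusion subcategories respectively, and Section \ref{appl} with conformal nets and compact quantum groups.

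\section{Preliminaries}\label{prelim}

\subsection{Tensor categories}

Let $\kk$ be an algebraically closed field. As in \cite{EGNO}, a \emph{tensor category} is a $\kk$-linear abelian rigid monoidal category with objects of finite length, finite dimensional spaces of morphisms, and $\End(\un)=\kk$. Its tensor product is exact, hence compatible with kernels, images and intersections of subobjects. We suppress associativity constraints, let an object stand for its identity morphism, and write $X^k$ for $X^{\ot k}$. A \emph{multiple} of $X$ is a finite direct sum of copies of $X$, and $[X:S]$ is the multiplicity of a simple object $S$ in $X$.

We denote by $\Lambda_\C$ the set of isomorphism classes of simple objects of $\C$. We denote by $\bra X$ the smallest full subcategory containing $X$ and $\un$ that is closed under direct sums, tensor products, duals and subquotients.

A tensor category $\C$ is \emph{finite} if, as an abelian category, it is equivalent to the category of finite dimensional modules over a finite dimensional algebra. This holds if all objects are subquotients of multiples of a single object \cite[Proposition 2.14]{D1}. In that case
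$$\fp(\C)=\sum_{S\in\Lambda_\C}\fp(S)\fp(P(S)),$$
where $P(S)$ is the projective cover of $S$. A \emph{fusion category} is a semisimple finite tensor category.

A tensor functor $F:\C\to\D$ is \emph{dominant} if every object of $\D$ is a subquotient of some $F(X)$. If $\C$ and $\D$ are finite and $R$ is the right adjoint of such an $F$, then \cite[Lemma 6.2.4]{EGNO}
\begin{equation}\label{index}
\fp(R(\un))=\fp(\C)/\fp(\D).
\end{equation}
This number is at least $1$, and is called the \emph{index} of $F$.

\subsection{\'Etale algebras}

An algebra $(A,m,u)$ is \emph{separable} if its multiplication $m$ has a section $\Delta:A\to A\ot A$ which is a morphism of bimodules. Putting $s=\Delta u$, we then have
\begin{equation}\label{sep}
\Delta=(m\ot A)(A\ot s)=(A\ot m)(s\ot A),\qquad ms=u.
\end{equation}
An algebra in a braided tensor category is \emph{\'etale} if it is nonzero, commutative and separable. It is \emph{connected} if $\Hom(\un,A)=\kk$.

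The following facts are standard for fusion categories \cite[Section 3]{DMNO}. We state them for the center $\Z(\C)$. They apply in particular to an \'etale algebra in a braided tensor category $\B$, by means of the embedding $\B\subset\Z(\B)$.

\begin{lemma}\label{lem-etale}
Let $\IA=(A,\sigma)$ be a nonzero commutative algebra in $\Z(\C)$ such that $A$ is separable in $\C$, and let $c=\sigma_A$. Then:
\begin{enumerate}
\item there is a morphism $\varepsilon:\IA\to\un$ such that $(A\ot\varepsilon)\Delta=\id_A$;
\item $\IA\cong\IA^*$, and $\Delta$ is a morphism of $\Z(\C)$, so that $\IA$ is \'etale;
\item $c^{-1}\Delta=(A\ot m)(c^{-1}s\ot A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c_1=c\ot A$ and $c_2=A\ot c$. Naturality of $\sigma$ gives $c_2c_1(A\ot s)=s\ot A$. Since $mc^{-1}=m$, we get from \eqref{sep}
\begin{equation}\label{twoways}
(A\ot m)(s\ot A)=(m\ot A)\,c_2^{-1}(s\ot A).
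\end{equation}
For $f:X\ot A\to Y\ot A$ define the partial trace
$$\tr(f)=(Y\ot \ev\, c_{\IA^*,\IA}^{-1})(f\ot A^*)(X\ot\coev):X\to Y.$$
It is natural in $X$ and $Y$, and $\tr(Z\ot f)=Z\ot\tr(f)$. Naturality of the braiding with respect to $\coev$ gives $\tr(c^{-1})=\id_A$. Let $\varepsilon=\tr(m)$, which is a morphism of $\Z(\C)$. Applying $\tr$ to \eqref{twoways} we find $(A\ot\varepsilon)s=ms=u$. Assertion (1) now follows from \eqref{sep}.

Let $\varphi:\IA\to\IA^*$ be the morphism with $\ev(\varphi\ot A)=\varepsilon m$. Assertion (1) reads $(A\ot\varepsilon m)(s\ot A)=\id_A$, that is, $(A\ot\varphi)s=\coev$. Hence $\varphi$ has a right inverse in $\C$. As $A$ and $A^*$ have the same length, $\varphi$ is an isomorphism. So $s=(A\ot\varphi^{-1})\coev$ is a morphism of $\Z(\C)$, which proves (2).

By (2) we also have $A\ot s=c_1c_2(s\ot A)$. The braid relation gives $c_1^{-1}c_2^{-1}c_1c_2=c_2c_1^{-1}$, so
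\begin{align*}
c^{-1}\Delta&=(A\ot m)\,c_1^{-1}c_2^{-1}(A\ot s)=(A\ot m)\,c_2c_1^{-1}(s\ot A)\\
&=(A\ot m)(c^{-1}s\ot A).\qedhere
\end{align*}
\end{proof}

An \'etale algebra $A$ is thus self-dual and contains $\un$. Consequently every object of $\bra A$ is a subquotient of a multiple of some $A^j$.

\subsection{Moderate growth}

An object $X$ has \emph{moderate growth} if there is a constant $C$ such that $X^k$ has length at most $C^k$ for all $k$. This is automatic in a finite tensor category, in the presence of a fiber functor, and in a rigid $C^*$-tensor category.

Let $A$ be an \'etale algebra in a braided tensor category $\B$. An \emph{$A$-dimension of weight $n$} is a real valued function $d$ on the objects of $\B$ which is additive on short exact sequences, positive on nonzero objects, and satisfies $d(A\ot X)=n\,d(X)$. If $\Lambda_\B$ is finite, $\fp$ is an $A$-dimension of weight $\fp(A)$. In general we use the classical construction of harmonic functions as limits of Green kernels.

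\begin{lemma}\label{lem-dim}
If $A$ has moderate growth, then $\bra A$ admits an $A$-dimension.
\end{lemma}

\begin{proof}
We may assume that $\bra A$ has infinitely many simple objects; their number is countable. Choose $n>C$. For $S$ simple and $X$ in $\bra A$ put
$$g_S(X)=\sum_{k\ge0}n^{-k}[A^k\ot X:S].$$
The series converges, $g_S$ is additive, $g_S(\un)>0$, and
$$g_S(A\ot X)=n\,\bigl(g_S(X)-[X:S]\bigr).$$
Hence $d_S=g_S/g_S(\un)$ satisfies $d_S(X)\le rn^j$ whenever $X$ is a subquotient of $(A^j)^{\oplus r}$. Along a suitable sequence of pairwise distinct $S$, the functions $d_S$ converge pointwise to an additive function $d\ge0$, with $d(\un)=1$ and $d(A\ot X)=n\,d(X)$.

Let $X\ne0$, and write $X^*$ as a subquotient of $(A^j)^{\oplus r}$. Since $\un$ is a quotient of $X^*\ot X$, we have $1\le rn^jd(X)$. So $d(X)>0$.
\end{proof}

\subsection{Cosets}

Let $\D$, $\E$ be fusion subcategories of a fusion category $\C$. Two simple objects $X$, $Y$ lie in the same \emph{$\D$-$\E$ double coset} if $Y$ occurs in $D\ot X\ot E$ for some $D\in\D$ and $E\in\E$. Taking $\D$ or $\E$ to be $\vect$, one obtains left and right cosets. For $B\subset\Lambda_\C$ put $\Rg_B=\sum_{X\in B}\fp(X)[X]$ in $K_0(\C)\ot\mathbb R$, and write $\Rg_\D$ for $\Rg_{\Lambda_\D}$. If $B$ is the double coset of $X$, then \cite[Section 2]{BB}
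\begin{equation}\label{coset}
\Rg_\D\,[X]\,\Rg_\E=\fp(X)\,\frac{\fp(\D)\fp(\E)}{\fp(\Rg_B)}\,\Rg_B.
\end{equation}

\section{Configurations of distinct points}\label{config}

In this section $\B$ is a braided tensor category with braiding $c$, $A$ is an \'etale algebra in $\B$, and $d$ is an $A$-dimension of weight $n$ on $\B$. Because of the braiding, we also have $d(X\ot A)=n\,d(X)$.

\subsection{Pairs and their width}

A \emph{pair} $(W,T)$ consists of an object $W$ and a left $A$-submodule $T$ of the free module $A\ot W$. For an object $Y$ and a subobject $K\subset W\ot Y$, put
$$T[K]=(A\ot K)\cap(T\ot Y).$$
If $W\ne0$, the \emph{width} of the pair is
$$w(W,T)=\sup\frac{d(T[K])}{d(K)},$$
the supremum being taken over all $Y$ and all nonzero $K\subset W\ot Y$. It lies between $0$ and $n$.

Define subobjects of $A\ot A\ot W$ by
$$T^\circ=(c_{A,A}\ot W)(A\ot T),\qquad T'=(A\ot T)\cap T^\circ\cap\ker(m\ot W).$$
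Let $\tau=A\ot c_{A,W}$. Since $\tau(c_{A,A}\ot W)=c_{A,A\ot W}$, we have
\begin{equation}\label{tau}
\tau(T^\circ)=T\ot A.
\end{equation}
As $\tau$ is a morphism of left $A$-modules, $T^\circ$ is a left submodule. So is $T'$, and $(T,T')$ is again a pair. We call it the \emph{derived pair} of $(W,T)$.

\begin{example}\label{ex-sets}
Let $A$ be the algebra of functions on a finite set $\Omega$, in $\B=\vect$. Let $W$ be the space of functions on a finite set $\Xi$, and $T$ the space of functions supported on a subset $\Theta\subset\Omega\times\Xi$. The width is the largest cardinality of a fiber of $\Theta\to\Xi$. The space $T'$ consists of the functions supported on the triples $(x,y,\xi)$ such that $x$ and $y$ are distinct points of the fiber over $\xi$.
\end{example}

\begin{proposition}\label{prop-key}
If $T\ne0$, then $w(T,T')\le w(W,T)-1$.
\end{proposition}

\begin{proof}
Put $w=w(W,T)$ and $w'=w(T,T')$, and suppose that $\eta=w'-w+1$ is positive. We will show that
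\begin{equation}\label{goal}
d(T'[K])\le(w'-\eta/n)\,d(K)
\end{equation}
for all $Y$ and all $K\subset T\ot Y$, which contradicts the definition of $w'$.

The derived pair of $(W\ot Y,T\ot Y)$ is $(T\ot Y,T'\ot Y)$, and these two pairs have widths at most $w$ and $w'$. Below we only use $w$ and $w'$ as upper bounds for the widths. So we may absorb $Y$ into $W$ and assume that $K\subset T$.

\smallskip
\emph{Step 1: if $K$ is an $A$-submodule of $T$, then $d(T'[K])\le(w-1)\,d(K)$.}

Let $P=(A\ot K)\cap T^\circ$. By \eqref{tau} we have $\tau(P)=T[c_{A,W}(K)]$, where $c_{A,W}(K)\subset W\ot A$. Hence $d(P)\le w\,d(K)$.

Since $K$ is a submodule, \eqref{sep} and Lemma \ref{lem-etale}(3) show that both $\Delta\ot W$ and $c_{A,A}^{-1}\Delta\ot W$ map $K$ into $A\ot K$. Therefore $\Delta\ot W$ maps $K$ into $P$, and $m\ot W$ maps $P$ onto $K$. The kernel of this epimorphism is $T'[K]$, so $d(T'[K])=d(P)-d(K)\le(w-1)\,d(K)$.

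\smallskip
\emph{Step 2: the morphism}
$$r=(m\ot W)(A\ot c_{A,W}^{-1}):A\ot W\ot A\to A\ot W$$
\emph{satisfies $(A\ot r)(T'\ot A)\subset T'$.}

By commutativity, $r=(m\ot W)\,c_{A,A\ot W}^{-1}$. So for any $K\subset A\ot W$, the image $r(K\ot A)$ is the submodule $AK$ generated by $K$. In particular $r(T\ot A)=T$, and $A\ot r$ maps $A\ot T\ot A$ into $A\ot T$.

Associativity gives $(m\ot W)(A\ot r)=r\,(m\ot W\ot A)$. Hence $A\ot r$ maps $\ker(m\ot W)\ot A$ into $\ker(m\ot W)$.

Lastly, naturality of the braiding gives $c_{A,W}\,r=(W\ot m)(c_{A,W}\ot A)$. With \eqref{tau} we obtain
$$\tau(A\ot r)(T^\circ\ot A)=(A\ot W\ot m)(T\ot A\ot A)=T\ot A.$$
Thus $A\ot r$ maps $T^\circ\ot A$ into $T^\circ$.

\smallskip
\emph{Step 3: proof of \eqref{goal}.}

Let $K\subset T$ be arbitrary. The morphism $r$ gives an exact sequence
$$0\to K_0\to K\ot A\to AK\to0,$$
where $K_0\subset T\ot A$ and $K\subset AK\subset T$. By Step 2, $A\ot r$ maps $T'[K]\ot A$ into $T'[AK]$, and the kernel of this map is $T'[K_0]$. Apply the definition of $w'$ to $K_0$, and Step 1 to $AK$:
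\begin{align*}
n\,d(T'[K])&\le w'\,d(K_0)+(w-1)\,d(AK)\\
&=nw'\,d(K)-\eta\,d(AK)\ \le\ (nw'-\eta)\,d(K).\qedhere
\end{align*}
\end{proof}

\subsection{The objects $M_k$}

Put $M_0=\un$ and $M_1=A$, and let $(M_k,M_{k+1})$ be the derived pair of $(M_{k-1},M_k)$. Thus $M_k\subset A^k$, and $M_k$ is stable under multiplication on the first factor. In Example \ref{ex-sets}, $M_k$ is the space of functions supported on the $k$-tuples of distinct points of $\Omega$.

\begin{corollary}\label{cor-pigeon}
Let $k\ge0$, let $Y$ be an object, and let $K\subset M_k\ot Y$. Then
\begin{equation}\label{pigeon}
d(M_{k+1}[K])\le(n-k)\,d(K).
\end{equation}
Moreover, let $P_0$ be the kernel of $\varepsilon\ot\id:M_{k+1}[K]\to K$. Then $P_0=0$ if $k+1\ge n$, and $d(P_0)\le(n-k-1)\,d(K)$ otherwise.
\end{corollary}

\begin{proof}
We have $w(M_0,M_1)=n$. By Proposition \ref{prop-key}, $w(M_k,M_{k+1})\le n-k$ as long as $M_k\ne0$. This proves \eqref{pigeon}.

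Let $P=M_{k+1}[K]$, and let $\bar K\subset K$ be its image under $\varepsilon\ot\id$. As $P$ is an $A$-submodule, $\Delta\ot\id$ maps $P$ into $A\ot P$. Composing with $A\ot\varepsilon\ot\id$ and using Lemma \ref{lem-etale}(1), we get $P\subset A\ot\bar K$, that is, $P=M_{k+1}[\bar K]$. Now \eqref{pigeon} gives
$$d(P_0)=d(P)-d(\bar K)\le(n-k-1)\,d(\bar K),$$
and both assertions follow.
\end{proof}

We will need two ways of recognizing subobjects of $M_k$. For $k\ge1$, let $Q_k\subset A^k$ be the intersection of the kernels of all morphisms $A^k\to A^{k-1}$, and put $Q_0=\un$. For $k\geq1$ put also
$$D_{k+1}=\bigcap_{\beta\in\End(A^k)}\ker\bigl((m\ot A^{k-1})(A\ot\beta)\bigr)\subset A^{k+1}.$$

\begin{lemma}\label{lem-incl}
For all $k\ge1$:
\begin{enumerate}
\item $Q_k\subset M_k\cap\ker(\varepsilon\ot A^{k-1})$;
\item $(A\ot M_k)\cap D_{k+1}\subset M_{k+1}$.
\end{enumerate}
\end{lemma}

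\begin{proof}
(1) Only the inclusion $Q_k\subset M_k$ needs proof, and it is trivial for $k=1$. Assume it for $k$. Then $Q_{k+1}\subset A\ot Q_k\subset A\ot M_k$. Since $Q_{k+1}$ is stable under all automorphisms of $A^{k+1}$, it also lies in $M_k^\circ$. It is killed by $m\ot A^{k-1}$, so it lies in $M_{k+1}$.

(2) The subobject $E=(A\ot M_k)\cap D_{k+1}$ is killed by $m\ot A^{k-1}$. By \eqref{tau}, it remains to show that $\tau(E)\subset M_k\ot A$, where $\tau=A\ot c_{A,A^{k-1}}$. This is trivial for $k=1$. For $k\ge2$, the inclusion $M_k\subset A\ot M_{k-1}$ gives $\tau(E)\subset A\ot M_{k-1}\ot A$. Taking $\beta=(\beta_0\ot A)\,c_{A,A^{k-1}}$ with $\beta_0\in\End(A^{k-1})$ in the definition of $D_{k+1}$, we get $\tau(E)\subset D_k\ot A$. We conclude by induction on $k$.
\end{proof}

\section{The subcategory generated by an \'etale algebra}\label{finite}

\begin{theorem}\label{thm-finite}
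Let $A$ be an \'etale algebra in a braided tensor category. The following assertions are equivalent:
\begin{enumerate}[(i)]
\item $A$ has moderate growth;
\item $\bra A$ is a finite tensor category.
\end{enumerate}
If they hold, then $A^k$ embeds in a multiple of $A^{k-1}$ for every integer $k\ge\fp(A)$. In particular every object of $\bra A$ is a subquotient of a multiple of $A^\ell$, where $\ell=\lceil\fp(A)\rceil-1$.
\end{theorem}

\begin{proof}
In a finite tensor category the length of an object is at most its Frobenius-Perron dimension, so (ii) implies (i).

Assume (i). By Lemma \ref{lem-dim}, $\bra A$ has an $A$-dimension, of weight $n$ say. Let $k\ge n$ be an integer. By Lemma \ref{lem-incl}(1), $Q_k$ lies in the kernel of $\varepsilon\ot\id:M_k\to M_{k-1}$. This kernel is zero, by Corollary \ref{cor-pigeon} applied to $K=M_{k-1}$. So a basis of $\Hom(A^k,A^{k-1})$ embeds $A^k$ in a multiple of $A^{k-1}$.

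It follows that every power of $A$ embeds in a multiple of $A^{\lceil n\rceil-1}$. Hence every object of $\bra A$ is a subquotient of such a multiple, and $\bra A$ is finite. We may now repeat the argument with $d=\fp$, which gives the remaining assertions.
\end{proof}

\begin{example}\label{ex-sym}
In characteristic zero, let $A$ be the algebra of functions on $\{1,\dots,n\}$ in $\Rep(S_n)$. Then $\bra A=\Rep(S_n)$ has dimension $n!$, and the sign representation first occurs in $A^{n-1}$. So the value of $\ell$ cannot be lowered.
\end{example}

\begin{remark}
None of the hypotheses can be dropped. For $t\in\mathbb C\setminus\mathbb N$, Deligne's category $\Rep(S_t)$ \cite{D2} is infinite and is generated by an \'etale algebra. Next, let $V$ be the standard representation of $SL_2(\mathbb C)$. The separable algebra $\End(V)$, and the commutative algebra $\un\oplus V$ with $V\cdot V=0$, have moderate growth and generate infinite categories.
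\end{remark}

\section{The dimension of the Galois closure}\label{bound}

For a real number $n\ge1$ put
$$b(n)=\sum_{0\le k<n}k!\binom nk\binom{n-1}k,$$
the sum being over integers $k$. The function $b$ is increasing. If $N\ge n$ is an integer, the substitution $i=N-1-k$ gives
\begin{equation}\label{bN}
b(n)\le b(N)=N!\sum_{i=0}^{N-1}\frac1{(i+1)!}\binom{N-1}i\le N!\sum_{i\ge0}\frac{N^i}{(i!)^2}\le N!\,e^{2\sqrt N}.
\end{equation}

\begin{theorem}\label{thm-bound}
Let $A$ be an \'etale algebra of moderate growth in a braided tensor category, and let $n=\fp(A)$. Then $\fp\bra A\le b(n)$.
\end{theorem}

For a permutation group, the argument below amounts to counting partial injections of size $k$ in two ways, after marking one of their $k$ arrows.

\begin{proof}
By Theorem \ref{thm-finite}, $\B=\bra A$ is finite. Let $\B^\op$ be the opposite category, with the same tensor product, and write $\bar X$ for $X$ regarded as an object of $\B^\op$. This is a braided finite tensor category. The duals of the structure morphisms of $A$ make $\overline{A^*}$ an \'etale algebra in $\B^\op$. Since $A^*\cong A$, the object $\bar A$ is thus an \'etale algebra. Denote by $\bar M_k$ and $\bar Q_k$ the subobjects of $\bar A^k$ attached to it in Section \ref{config}.

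We work in the braided finite tensor category $\B\bx\B^\op$, with $d=\fp$. It contains the \'etale algebras $A_1=A\bx\bar\un$ and $A_2=\un\bx\bar A$. Both have dimension $n$, and their configuration objects are $M_k\bx\bar\un$ and $\un\bx\bar M_k$.

\smallskip
\emph{Step 1: a filtration.}

Identify $\B$ with the category of finite dimensional modules over a finite dimensional algebra $\Gamma$. Then $\B\bx\B^\op$ is the category of finite dimensional $\Gamma$-bimodules, and $X\bx\bar Y=\Hom_\kk(Y,X)$. The action maps $\rho_X:\Gamma\to X\bx\bar X$ exhibit the bimodule $\Gamma$ as the end $\int_XX\bx\bar X$. The multiplicity of $S'\bx\bar S$ in $\Gamma$ is $[P(S):S']$, whence
$$d(\Gamma)=\fp(\B).$$

Put $\rho_k=\rho_{A^k}$, $J_k=\ker\rho_k$ and $J_{-1}=\Gamma$. The $J_k$ decrease because $\un\subset A$. By Theorem \ref{thm-finite}, $J_\ell=0$ for $\ell=\lceil n\rceil-1$. So the objects
$$G_k=\rho_k(J_{k-1})\cong J_{k-1}/J_k,\qquad G_k\subset A^k\bx\bar A^k,$$
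satisfy $d(G_0)=1$ and $\fp(\B)=\sum_{0\le k<n}d(G_k)$. It is therefore enough to prove that
\begin{equation}\label{rec}
k\,d(G_k)\le(n-k+1)(n-k)\,d(G_{k-1})\qquad(1\le k<n).
\end{equation}

\smallskip
\emph{Step 2: three properties of $G_k$.}
\begin{enumerate}[(a)]
\item For $\beta\in\End(A^k)$, the morphisms $\beta\bx\id$ and $\id\bx\bar\beta$ agree on $G_k$.
\item $G_k\subset Q_k\bx\bar Q_k\subset M_k\bx\bar M_k$.
\item $G_k\subset A_1\ot A_2\ot G_{k-1}$ for $k\ge1$.
\end{enumerate}
Property (a) says that $\beta$ commutes with the action of $\Gamma$. For (b), which is trivial if $k=0$, let $x\in J_{k-1}$. For all morphisms $f:A^k\to A^{k-1}$ and $g:A^{k-1}\to A^k$ we have $f\rho_k(x)=0$ and $\rho_k(x)g=0$. This is the first inclusion, and the second is Lemma \ref{lem-incl}(1).

For (c), the functor $\Phi=A_1\ot A_2\ot-$ has a left adjoint, so it preserves ends. The morphisms $\rho_{A\ot X}:\Gamma\to\Phi(X\bx\bar X)$ are dinatural in $X$. Hence there is $\delta:\Gamma\to\Phi(\Gamma)$ such that $\rho_{A\ot X}=\Phi(\rho_X)\,\delta$ for all $X$. Taking $X=A^{k-2}$ and using the exactness of $\Phi$, we get $\delta(J_{k-1})\subset\Phi(J_{k-2})$; for $k=1$ this inclusion is trivial. Taking $X=A^{k-1}$, we get $G_k\subset\Phi(G_{k-1})$.

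\smallskip
\emph{Step 3: an upper bound.}

Fix $k$ with $1\le k<n$, and put
$$U=(A_2\ot G_{k-1})\cap(A^{k-1}\bx\bar Q_k),\qquad V=(A_1\ot U)\cap(M_k\bx\bar A^k).$$
By (b), $G_{k-1}\subset M_{k-1}\bx\bar M_{k-1}$. By Lemma \ref{lem-incl}(1), $U$ lies in the object $P_0$ which Corollary \ref{cor-pigeon} attaches to the algebra $A_2$ and to $K=G_{k-1}$. So $d(U)\le(n-k)\,d(G_{k-1})$.

Next, $U\subset M_{k-1}\bx\bar A^k$, so \eqref{pigeon} applies to the algebra $A_1$ and to $K=U$. It gives
$$d(V)\le(n-k+1)\,d(U)\le(n-k+1)(n-k)\,d(G_{k-1}).$$

\smallskip
\emph{Step 4: a lower bound.}

The object $V$ is an $A_1$-submodule of $A^k\bx\bar A^k$, and it contains $G_k$ by (b) and (c). So $(m\ot A^{k-1})\bx\id$ restricts to a morphism
$$a:A_1\ot G_k\to V.$$
Let $\beta\in\End(A^k)$. By (a), the restriction of $\bigl((m\ot A^{k-1})(A\ot\beta)\bigr)\bx\id$ to $A_1\ot G_k$ equals $(\id\bx\bar\beta)\,a$. Hence $\ker a\subset D_{k+1}\bx\bar A^k$. By (b) and Lemma \ref{lem-incl}(2), we conclude that
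$$\ker a\subset(A_1\ot G_k)\cap(M_{k+1}\bx\bar A^k).$$
Now \eqref{pigeon} gives $d(\ker a)\le(n-k)\,d(G_k)$. Therefore
$$d(V)\ge n\,d(G_k)-d(\ker a)\ge k\,d(G_k).$$
Together with Step 3, this proves \eqref{rec}.
\end{proof}

\begin{corollary}\label{cor-list}
Let $N$ be a positive integer.
\begin{enumerate}
\item Only finitely many real numbers $n\le N$ occur as the Frobenius-Perron dimension of an \'etale algebra of moderate growth in a braided tensor category.
\item Assume that $\kk$ has characteristic zero. Up to equivalence, there are only finitely many pairs $(\B,A)$ where $\B$ is a semisimple braided tensor category and $A$ is a connected \'etale algebra of moderate growth with $\B=\bra A$ and $\fp(A)\le N$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm-bound}, $\bra A$ has at most $b(N)$ simple objects, each of dimension at most $\sqrt{b(N)}$. So the structure constants of its Grothendieck ring are at most $b(N)$, and the coefficients of $[A]$ are at most $N$. This leaves finitely many possibilities for the ring and for $[A]$, which proves (1).

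For (2) we use Ocneanu rigidity \cite[Section 2.7]{ENO}. In characteristic zero a fusion ring has finitely many categorifications, and a fusion category has finitely many braidings and finitely many indecomposable semisimple module categories. It remains to note that a connected \'etale algebra $A$ is the internal endomorphism algebra of the simple object $A$ of the indecomposable semisimple module category $\B_A$.
\end{proof}

\begin{remark}
We know no example with $\fp(A)\le N$ and $\fp\bra A>N!$. Our argument does not exclude one, since the inequalities \eqref{rec} are not all equalities even for the symmetric group.
\end{remark}

\section{Tensor functors of bounded index}\label{functors}

We first restate our results for categories without a braiding.

\begin{proposition}\label{prop-central}
Let $\C$ be a tensor category, and let $\IA=(A,\sigma)$ be a nonzero commutative algebra in $\Z(\C)$ such that $A$ is separable and of moderate growth in $\C$. Then $\bra\IA$ and $\bra A$ are finite. With $n=\fp(A)$ we have
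$$\fp\bra A\le\fp\bra\IA\le b(n),$$
and every object of $\bra A$ is a subquotient of a multiple of $A^{\lceil n\rceil-1}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-etale}, $\IA$ is \'etale. It has moderate growth because the forgetful functor $\Z(\C)\to\C$ is exact and faithful. This functor restricts to a dominant functor $\bra\IA\to\bra A$, so the assertions follow from Theorems \ref{thm-finite} and \ref{thm-bound} and from \eqref{index}.
\end{proof}

For the rest of this section and in the next one, $\kk$ has characteristic zero.

Let $F:\C\to\D$ be a dominant tensor functor between fusion categories, with right adjoint $R$. The object $A=R(\un)$ underlies a commutative algebra $\IA$ in $\Z(\C)$, and $F$ is equivalent to the free module functor $\C\to\C_\IA$ \cite{BN1}. For simple objects $X$, $Y$ of $\C$, write $X\sim^FY$ if $F(X)$ and $F(Y)$ have a common simple summand. Equivalently, $Y$ occurs in $A\ot X$. The transitive closure of $\sim^F$ is $\approx^F$, and its classes are the cosets of $\bra A$ \cite[Section 3]{BB}.

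\begin{theorem}\label{thm-functor}
Let $F:\C\to\D$ be a dominant tensor functor of index $n$ between fusion categories. Then:
\begin{enumerate}
\item $\fp\bra{R(\un)}\le b(n)$;
\item every class of $\approx^F$ has at most $b(n)$ elements;
\item if $X\approx^FY$, there is a chain $X=X_0\sim^F\dots\sim^FX_\ell=Y$ with $\ell<n$.
\end{enumerate}
Moreover, for each $N$ there is a finite list of braided fusion categories $\B_i$ with connected \'etale algebras $A_i$, having the following property. Every $F$ as above with $n\le N$ is equivalent to the free module functor $\C\to\C_{\iota(A_i)}$, for some $i$ and some fully faithful braided tensor functor $\iota:\B_i\to\Z(\C)$.
\end{theorem}

\begin{proof}
The algebra $A$ is connected. It is separable, because its category of modules is semisimple \cite[Proposition 2.7]{DMNO}. Its dimension is $n$ by \eqref{index}. So Proposition \ref{prop-central} applies and gives (1). It also shows that if $X\approx^FY$, then $Y$ occurs in $A^\ell\ot X$ with $\ell=\lceil n\rceil-1$. This gives (3).

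Let $B$ be a class of $\approx^F$ and let $X\in B$. The coefficient of $[X]$ in $\Rg_{\bra A}[X]$ is at least $1$. By \eqref{coset}, this means that
$$\fp(X)^2\ge\fp(\Rg_B)/\fp\bra A.$$
Summing over $X\in B$, we get $|B|\le\fp\bra A$, which proves (2).

Lastly, $\Z(\C)$ is a fusion category \cite[Theorem 2.15]{ENO}. So $(\bra\IA,\IA)$ is one of the finitely many pairs of Corollary \ref{cor-list}(2).
\end{proof}

A fusion category is called \emph{simple} if it has no fusion subcategory other than $\vect$ and itself. The next result corresponds to the fact that a simple group with a subgroup of index $n>1$ embeds in $S_n$.

\begin{corollary}
For each $N$, only finitely many simple fusion categories admit a dominant tensor functor of index $n$, with $1<n\le N$, to a fusion category.
\end{corollary}

\begin{proof}
The algebra $A$ is connected and different from $\un$, so $\bra A\ne\vect$. Hence $\C=\bra A$ has dimension at most $b(N)$. We conclude by Ocneanu rigidity, as in Corollary \ref{cor-list}.
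\end{proof}

\begin{corollary}
Let $K$ be a Hopf subalgebra of index $n$ in a semisimple Hopf algebra $H$. Then $HK^+$ contains a Hopf ideal of codimension at most $n!\,e^{2\sqrt n}$ in $H$.
\end{corollary}

\begin{proof}
The restriction functor $\Rep(H)\to\Rep(K)$ is dominant of index $n$, and $A\cong H/HK^+$. We have $\bra A=\Rep(H/I)$ for a Hopf ideal $I$. This ideal annihilates $H/HK^+$, so $I\subset HK^+$. Finally $\dim H/I=\fp\bra A$, and we apply Theorem \ref{thm-functor} and \eqref{bN}.
\end{proof}

\section{The core of a fusion subcategory}\label{core}

Let $\C$ be a fusion category. The \emph{index} of a fusion subcategory $\D$ is $[\C:\D]=\fp(\C)/\fp(\D)$.

Let $\Z_\D(\C)$ be the fusion category of objects of $\C$ equipped with a half-braiding against the objects of $\D$. Let $A_\D$ be the image of $\un$ under the right adjoint of the forgetful functor $\Z(\C)\to\Z_\D(\C)$, and put $L=A_\vect$. By \cite[Theorem 4.10]{DMNO}, the map $\D\mapsto A_\D$ is an anti-isomorphism from the lattice of fusion subcategories of $\C$ onto the lattice of \'etale subalgebras of $L$, and $\fp(A_\D)=[\C:\D]$. In particular, the indices of fusion subcategories form a discrete set, by Corollary \ref{cor-list}.

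We need a form of Mackey's intertwining number theorem. For related results on the algebra of double cosets, see \cite{Bi,DNRX}.

\begin{lemma}\label{lem-mackey}
The number of $\D$-$\E$ double cosets of $\C$ is the dimension of $\Hom_{\Z(\C)}(A_\E,A_\D)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the half-braiding of $L$, let $\chi:L\to\un$ be the counit of the adjunction, and put $\pi_X=(X\ot\chi)\sigma_X:L\ot X\to X$. These morphisms identify $L$ with $\bigoplus_{X\in\Lambda_\C}X\ot X^*$ (see \cite[Section 9.2]{EGNO}). In other words, they identify $\Hom_\C(V,L)$ with the space of natural transformations from $V\ot-$ to the identity. They satisfy
\begin{equation}\label{pi}
\pi_{Y\ot X}=(Y\ot\pi_X)(\sigma_Y\ot X).
\end{equation}

Let $V_0$ be the largest subobject of $L$ in $\C$ on which $\pi_E=\chi\ot E$ for all $E\in\E$. By adjunction, $A_\E$ is the largest subobject of $L$ in $\Z(\C)$ which is contained in $V_0$. Equivalently, it is the largest subobject $V$ in $\C$ such that $\sigma_X(V\ot X)\subset X\ot V_0$ for all $X$. By \eqref{pi}, this condition means that $\pi_{X\ot E}=\pi_X\ot E$ on $V$, for all $X\in\C$ and $E\in\E$.

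Now a morphism $g:\un\to L$ of $\C$ corresponds to a natural endomorphism $\phi$ of the identity, that is, to a function on $\Lambda_\C$. By the above, $g$ factors through $A_\E$ if and only if $\phi_{X\ot E}=\phi_X\ot E$ for all $X$ and all $E\in\E$. By \eqref{pi}, $g$ is a morphism of $\Z_\D(\C)$ if and only if $\phi_{D\ot X}=D\ot\phi_X$ for all $X$ and all $D\in\D$. So $\Hom_{\Z_\D(\C)}(\un,A_\E)$ is the space of functions on the set of double cosets. By semisimplicity it has the same dimension as $\Hom_{\Z_\D(\C)}(A_\E,\un)=\Hom_{\Z(\C)}(A_\E,A_\D)$.
\end{proof}

\begin{theorem}\label{thm-core}
Let $\D$ be a fusion subcategory of index $n$ in a fusion category $\C$. There is a fusion subcategory $\N\subset\D$ such that:
\begin{enumerate}
\item $[\C:\N]\le b(n)$;
\item the left and right cosets of $\N$ in $\C$ coincide;
\item $\Rg_\N$ is central in $K_0(\C)\ot\mathbb R$.
\end{enumerate}
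\end{theorem}

\begin{proof}
Let $\B=\bra{A_\D}\subset\Z(\C)$, and let $L_0$ be the largest subobject of $L$ which belongs to $\B$. It is the image of $\un$ under the right adjoint of the forgetful functor $\B\to\C$. So it is an \'etale subalgebra of $L$ \cite[Lemma 3.5]{DMNO}, and it contains $A_\D$. Hence $L_0=A_\N$ for a fusion subcategory $\N\subset\D$. By \eqref{index}, applied to the functor from $\B$ onto its dominant image in $\C$, and by Theorem \ref{thm-bound},
$$[\C:\N]=\fp(L_0)\le\fp(\B)\le b(n).$$

As $L_0$ is a sum of isotypic components of $L$, the spaces $\End(L_0)$, $\Hom(L_0,L)$ and $\Hom(L,L_0)$ have the same dimension. By Lemma \ref{lem-mackey}, there are as many $\N$-$\N$ double cosets as left cosets, and as right cosets. Each double coset is a union of left cosets and a union of right cosets, so it is a single one of each. This proves (2). Formula \eqref{coset} then gives $\Rg_\N[X]=[X]\Rg_\N$ for every simple object $X$, which proves (3).
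\end{proof}

\begin{example}
For $\C=\vect_G$ and $\D=\vect_H$, the category $\N$ constructed above is the one attached to the normal core of $H$ in $G$.
\end{example}

\begin{remark}
Properties (2) and (3) hold for the kernel of a normal tensor functor \cite[Section 4]{BB}, but $\N$ cannot always be chosen to be such a kernel. Indeed, kernels have a fiber functor. If $\D$ is a large Deligne power of the Fibonacci category and $\C=\D\bx\vect_{\mathbb Z/2}$, then $[\C:\D]=2$, while the only kernel contained in $\D$ is $\vect$.
\end{remark}

\section{On conformal nets and compact quantum groups}\label{appl}

In this section $\kk=\mathbb C$.

\subsection{Conformal subnets}

Let $\mathfrak A\subset\mathfrak B$ be an inclusion of local conformal nets with finite Jones index. By \cite[Theorem 4.9]{LR}, its dual canonical endomorphism $\theta$ is a commutative Q-system, hence an \'etale algebra, in the braided $C^*$-tensor category of DHR endomorphisms of $\mathfrak A$ with finite statistics. The statistical dimension of $\theta$ is the index $[\mathfrak B:\mathfrak A]$.

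\begin{corollary}
Let $n=[\mathfrak B:\mathfrak A]$. Then $\theta$ generates a fusion category of dimension at most $b(n)$. In particular, the subfactors $\mathfrak A(I)\subset\mathfrak B(I)$ have finite depth, and $n$ is a cyclotomic integer. Every bounded interval contains only finitely many indices of conformal subnets.
\end{corollary}

\begin{proof}
The statistical dimension is additive, multiplicative, and at least $1$ on nonzero objects. So $\theta$ has moderate growth, and $\bra\theta$ is a fusion category by Theorem \ref{thm-finite}. On it the statistical dimension is a positive character, hence equal to $\fp$. The bound and the last assertion follow from Theorem \ref{thm-bound} and Corollary \ref{cor-list}.

Each of the finitely many simple objects of $\bra\theta$ restricts to a finite sum of irreducible endomorphisms of $\mathfrak A(I)$, whence the finite depth. Frobenius-Perron dimensions in a fusion category are cyclotomic integers by \cite[Corollary 8.54]{ENO}.
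\end{proof}

\subsection{Quantum subgroups of finite index}

Let $\mathbb G$ be a compact quantum group, with Hopf $*$-algebra $\mathcal O(\mathbb G)$ of matrix coefficients. A closed quantum subgroup $\mathbb H$ has \emph{index} $n$ if the coideal subalgebra $\mathcal O(\mathbb G/\mathbb H)$ has dimension $n$. Following \cite{Wa}, $\mathbb G$ is \emph{connected} if $\mathbb C$ is the only finite dimensional Hopf $*$-subalgebra of $\mathcal O(\mathbb G)$.

\begin{corollary}
If $\mathbb H$ has finite index $n$ in $\mathbb G$, then $\mathcal O(\mathbb G/\mathbb H)$ lies in a Hopf $*$-subalgebra of $\mathcal O(\mathbb G)$ of dimension at most $n!\,e^{2\sqrt n}$. In particular, a connected compact quantum group has no proper closed quantum subgroup of finite index.
\end{corollary}

\begin{proof}
The algebra $A=\mathcal O(\mathbb G/\mathbb H)$ is a braided commutative Yetter-Drinfeld algebra (see \cite{NY}). It is therefore a commutative algebra in the center of $\Rep(\mathbb G)$.

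It is also a finite dimensional $C^*$-algebra, on which the Haar state is faithful and invariant. For the corresponding inner product, $m^*$ is an equivariant morphism of bimodules and $mm^*$ is invertible. So $m^*(mm^*)^{-1}$ shows that $A$ is separable in $\Rep(\mathbb G)$.

By Proposition \ref{prop-central}, $\bra A$ is a fusion category. Since it has a fiber functor, $\fp$ is the vector space dimension on it, and $\fp\bra A\le b(n)$. The matrix coefficients of its objects span a Hopf $*$-subalgebra of dimension $\fp\bra A$. This subalgebra contains $A$, because $A$ is a coideal. We conclude by \eqref{bN}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} P. Balmer, \emph{Splitting tower and degree of tt-rings}, Algebra Number Theory \textbf{8} (2014), 767--779.

\bibitem{BI} G. M. Bergman and I. M. Isaacs, \emph{Rings with fixed-point-free group actions}, Proc. London Math. Soc. (3) \textbf{27} (1973), 69--87.

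\bibitem{Bi} M. Bischoff, \emph{Generalized orbifold construction for conformal nets}, Rev. Math. Phys. \textbf{29} (2017), 1750002.

\bibitem{BB} A. Brugui\`eres and S. Burciu, \emph{On normal tensor functors and coset decompositions for fusion categories}, Appl. Categ. Structures \textbf{23} (2015), 591--608.

\bibitem{BN1} A. Brugui\`eres and S. Natale, \emph{Exact sequences of tensor categories}, Int. Math. Res. Not. IMRN (2011), no. 24, 5644--5705.

\bibitem{BN2} A. Brugui\`eres and S. Natale, \emph{Central exact sequences of tensor categories, equivariantization and applications}, J. Math. Soc. Japan \textbf{66} (2014), 257--287.

\bibitem{BKK} S. Burciu, L. Kadison and B. K\"ulshammer, \emph{On subgroup depth}, Int. Electron. J. Algebra \textbf{9} (2011), 133--166.

\bibitem{CKL} S. Carpi, Y. Kawahigashi and R. Longo, \emph{On the Jones index values for conformal subnets}, Lett. Math. Phys. \textbf{92} (2010), 99--108.

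\bibitem{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. \textbf{677} (2013), 135--177.

\bibitem{D1} P. Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift, Vol. II, Birkh\"auser, 1990, 111--195.

\bibitem{D2} P. Deligne, \emph{La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel}, Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., 2007, 209--273.

\bibitem{DNRX} C. Dong, S.-H. Ng, L. Ren and F. Xu, \emph{Categorical orbifold theory}, arXiv:2611.15630.

\bibitem{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.

\bibitem{ENO} P. Etingof, D. Nikshych and V. Ostrik, \emph{On fusion categories}, Ann. of Math. (2) \textbf{162} (2005), 581--642.

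\bibitem{Lo} R. Longo, \emph{Conformal subnets and intermediate subfactors}, Comm. Math. Phys. \textbf{237} (2003), 7--30.

\bibitem{LR} R. Longo and K.-H. Rehren, \emph{Nets of subfactors}, Rev. Math. Phys. \textbf{7} (1995), 567--597.

\bibitem{NY} S. Neshveyev and M. Yamashita, \emph{Categorical duality for Yetter-Drinfeld algebras}, Doc. Math. \textbf{19} (2014), 1105--1139.

\bibitem{Pa} B. Pauwels, \emph{Quasi-Galois theory in symmetric monoidal categories}, Algebra Number Theory \textbf{11} (2017), 1891--1920.

\bibitem{Ri} M. A. Rieffel, \emph{Normal subrings and induced representations}, J. Algebra \textbf{59} (1979), 364--386.

\bibitem{Sk} S. Skryabin, \emph{Projectivity and freeness over comodule algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 2597--2623.

\bibitem{Wa} S. Wang, \emph{Simple compact quantum groups I}, J. Funct. Anal. \textbf{256} (2009), 3313--3341.

\end{thebibliography}

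\end{document}
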